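\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theo}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\sP}{\mathsf{P}}
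\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\ootimes}{\,\overline{\otimes}\,}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Decompositions of Gaussian crossed products]{Unique group measure space decomposition for mixing Gaussian actions and their factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\curvearrowright X$ be a free factor of a mixing Gaussian action. We show that $L^\infty(X)\rtimes\Gamma$ has a unique group measure space Cartan subalgebra as soon as $\Gamma$ has an infinite subgroup with the relative property (T), normal or not. If a tensor power of the underlying representation is tempered, as for Bernoulli shifts, the same holds for every non-amenable weakly amenable group and for every group without Ozawa's property (S). This yields new W$^*$-superrigid actions, among them the Bernoulli shifts of all non-amenable inner amenable ICC groups.
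\end{abstract}

\maketitle

\section{Introduction}

A free ergodic probability measure preserving (pmp) action $\Gamma\curvearrowright X$ is \emph{W$^*$-superrigid} if every free ergodic pmp action with an isomorphic crossed product is conjugate to it. The inclusion $A=L^\infty(X)\subset M=A\rtimes\Gamma$ encodes exactly the orbit equivalence class of the action \cite{Si55}. So the problem has two halves: locating $A$ inside $M$, and proving orbit equivalence (OE) superrigidity. This article is about the first half.

We say that $M$ has a \emph{unique group measure space Cartan subalgebra} if, whenever $M=q(B_1\rtimes\Lambda)q$ for a free ergodic pmp action $\Lambda\curvearrowright B_1$ and a projection $q\in B_1$, the subalgebra $B_1q$ is unitarily conjugate to $A$. Since $\Lambda$ can be replaced by $\Lambda\times\Z/n\Z$, this takes care of all amplifications. A representation is \emph{tempered} if it is weakly contained in the regular one.

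After the work of Ioana \cite{Io11} and Ioana--Popa--Vaes \cite{IPV13} on Bernoulli shifts, Boutonnet obtained the following result.

\begin{theo}[Boutonnet, \cite{Bo13}]
Let $\pi$ be a mixing orthogonal representation of an ICC group $\Gamma$. Its Gaussian action is W$^*$-superrigid if $\Gamma$ has an infinite normal subgroup with the relative property (T). It is also W$^*$-superrigid if $\Gamma$ is a non-amenable product of two infinite groups and $\pi$ has a tempered tensor power.
\end{theo}

For Bernoulli shifts, \cite[Theorem 10.1]{IPV13} allows chains of almost normal subgroups, and coinduced actions are treated in \cite{Dr17}. These proofs need a rigid subgroup that is normal enough to control the whole group. Popa conjectured that the Bernoulli shift of \emph{any} non-amenable group gives a factor with a unique Cartan subalgebra (see \cite[Problem III]{Io18}).

For some groups this holds for all free ergodic pmp actions. Examples are free products \cite{Io15}, and non-amenable weakly amenable groups that have positive first $\ell^2$-Betti number, are biexact, or are properly proximal \cite{PV14a,PV14b,BIP21}. Group measure space uniqueness for Bernoulli shifts of all non-amenable weakly amenable groups was proposed as a next step in \cite[Chapter V]{Bo14}. The closest result that we know of is the following.

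\begin{theo}[Ding, \cite{Di24}]
Let $\Gamma$ be a non-amenable ICC group, weakly amenable with Cowling--Haagerup constant $1$. If $L^\infty([0,1]^\Gamma)\rtimes\Gamma=L^\infty(Y)\rtimes\Lambda$ for a free ergodic \emph{algebraic} action $\Lambda\curvearrowright Y$, then the two Cartan subalgebras are unitarily conjugate.
\end{theo}

Our first theorem needs neither normality nor the ICC condition, and it applies to all free factors (quotient actions) of the Gaussian action.

\begin{thma}
Let $\Gamma$ be a countable group having an infinite subgroup with the relative property (T). Let $\Gamma\curvearrowright X$ be a free factor of the Gaussian action of a mixing representation. Then $L^\infty(X)\rtimes\Gamma$ has a unique group measure space Cartan subalgebra.
\end{thma}

Recall that $\Gamma$ has \emph{property (S)} if there is a map $\mu:\Gamma\to\Prob(\Gamma)$ with
\[\lim_{k\to\infty}\|\mu(gkh)-g\cdot\mu(k)\|_1=0\quad\text{for all } g,h\in\Gamma.\]
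Ozawa's \emph{biexact} groups are the exact groups with this property \cite[Chapter 15]{BO08}. Property (S) fails for non-amenable inner amenable groups. It also fails whenever some infinite subgroup has non-amenable centralizer (Lemma \ref{notS}).

\begin{thmb}
Let $\Gamma$ be a non-amenable countable group which is weakly amenable or does not have property (S). Let $\Gamma\curvearrowright X$ be a free factor of the Gaussian action of a mixing representation with a tempered tensor power; for instance, any non-trivial Bernoulli shift. Then $L^\infty(X)\rtimes\Gamma$ has a unique group measure space Cartan subalgebra.
\end{thmb}

In particular, Ding's theorem holds without the ICC assumption, for any Cowling--Haagerup constant, and for arbitrary free ergodic actions of $\Lambda$.

For the actions in Theorems A and B, OE-superrigidity therefore implies W$^*$-superrigidity. With the OE results of \cite{Po07,Po08} this gives back Boutonnet's theorem. It also gives the following.

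\begin{thmc}
Let $\Gamma$ be a non-amenable ICC group. The following actions are W$^*$-superrigid:
\begin{enumerate}[(1)]
\item all free factors of mixing Gaussian actions, if $\Gamma$ has an infinite subgroup with the relative property (T) that is wq-normal in the sense of \cite{Po07};
\item all free factors of Bernoulli shifts, if $\Gamma$ is inner amenable;
\item the Bernoulli shift $\Gamma\curvearrowright[0,1]^\Gamma$, if $\Gamma$ is exact and not properly proximal.
\end{enumerate}
\end{thmc}

\subsection*{Steps of the proof}
Let $M\subset\cM=\cA\rtimes\Gamma$, where $\Gamma\curvearrowright\cA$ is the Gaussian action. Suppose that $M=B\rtimes\Lambda$ with $B$ not conjugate to $A$.

\begin{enumerate}[\bf Step (1).]
\item The canonical unitaries $v_s$, $s\in\Lambda$, leave $L\Gamma$ behind: $\|E_{L\Gamma}(xv_sy)\|_2\to0$ as $s\to\infty$, for all $x,y\in\cM$.
\item Through the dual coaction $bv_s\mapsto v_s\otimes bv_s$ of Popa and Vaes \cite{PV10}, we obtain a homomorphism $\Gamma\to\cU(\cM\ootimes M)$ that leaves $L\Gamma\ootimes M$ behind in the same sense.
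\item Such a homomorphism rules out infinite subgroups with the relative property (T). Under the temperedness assumption, it forces property (S).
\end{enumerate}

Step (1) is the main new ingredient. It strengthens the localization theorems of Ioana \cite[Section 6]{Io11} and Boutonnet \cite[Section 3]{Bo13}. There the normalizing unitaries must lie in $L\Gamma$, so one first has to conjugate the image of $L\Gamma$ under the coaction back into $L\Gamma\ootimes L\Gamma$. That is where normality is used. In Theorem \ref{key} the normalizing elements are arbitrary, and a positivity argument detects any component they have along $L\Gamma$. As in \cite{Bo13}, higher order mixing of Gaussian actions is behind the estimates.

Step (2) is in the spirit of the transfer of rigidity in \cite{PV10}. Step (3) uses Popa's malleable deformation \cite{Po06a,Po08} in its Gaussian form \cite{Fu07,PS12}, the arrays of Chifan and Sinclair \cite{CS13}, and tensor powers as in \cite{Bo12}. Its second half is modelled on the biexactness of $\Z\wr\Gamma$ relative to $\Gamma$ \cite[Section 15.3]{BO08}. The idea of playing that fact against a comultiplication is due to Ding \cite{Di24}.

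\subsection*{What remains open}
We do not prove Popa's conjecture. Our argument says nothing about uniqueness among Cartan subalgebras that do not come from free actions. For group measure space Cartan subalgebras, it shows that a counterexample $\Gamma$ must have property (S), must fail to be weakly amenable, and must have no infinite subgroup with the relative property (T). Such groups exist: $\Z\wr\mathbb F_2$ is one \cite{BO08,CSV12,Oz12}, and we cannot decide that case.

\subsection*{Organization of the article}
Section 2 fixes notation and collects the facts we need on intertwining, Gaussian actions and property (S). Section 3 proves the localization theorem behind Step (1), and Section 4 carries out Step (3). Section 5 contains Step (2) and the proofs of the theorems.

\section{Preliminaries}

\subsection{Intertwining by bimodules}

\begin{thm}[Popa, {\cite[Section 2]{Po06a}}]\label{intertwining}
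Let $P,Q$ be von Neumann subalgebras of a separable tracial von Neumann algebra $M$. The following are equivalent, and we then write $P\prec_MQ$.
\begin{itemize}
\item There are projections $p\in P$, $q\in Q$, a unital normal $*$-homomorphism $\varphi:pPp\to qQq$ and a non-zero partial isometry $v\in pMq$ with $xv=v\varphi(x)$ for all $x\in pPp$.
\item The bimodule $L^2(\langle M,e_Q\rangle,\Tr)$ has a non-zero $P$-central vector.
\item No sequence $v_i\in\cU(P)$ satisfies $\|E_Q(xv_iy)\|_2\to0$ for all $x,y\in M$.
\end{itemize}
\end{thm}

If $A,B$ are Cartan subalgebras of a II$_1$ factor $M$ and $B\prec_MA$, then $A$ and $B$ are unitarily conjugate \cite[Theorem A.1]{Po06b}.

\subsection{Gaussian actions}\label{gauss}
For a separable real Hilbert space $H$, let $\cA(H)$ be the abelian tracial von Neumann algebra generated by unitaries $W(\xi)$, $\xi\in H$, with
\[W(\xi+\eta)=W(\xi)W(\eta),\qquad \tau(W(\xi))=\exp(-\|\xi\|^2/2).\]
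The space $L^2(\cA(H))$ is the symmetric Fock space of $H$, graded by the degree of Hermite polynomials. For a closed subspace $F\subset H$, the conditional expectation onto $\cA(F)$ is the second quantization of the projection onto $F$.

Throughout, $\Gamma$ is a countably infinite group and $\pi:\Gamma\to\mathcal O(H)$ is mixing. The Gaussian action on $\cA=\cA(H)$, given by $\sigma_g(W(\xi))=W(\pi_g\xi)$, is then mixing. For the regular representation it is the Bernoulli shift with diffuse base, of which every Bernoulli shift is a factor. We put
\[\cM=\cA\rtimes\Gamma,\qquad L=L\Gamma\subset\cM,\]
and we write $x=\sum_gx(g)u_g$ for the Fourier expansion of $x\in\cM$.

From $E_L(aya')=\sum_gy(g)\tau(a\sigma_g(a'))u_g$, for $a,a'\in\cA$ and $y\in L$, we get
\begin{equation}\label{mix1}
\|E_L(xy_nx')\|_2\to0\quad\text{if } x,x'\in\cM\ominus L \text{ and } y_n\in L \text{ is bounded and weakly null.}
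\end{equation}
From $E_L(u_gau_h)=\tau(a)u_{gh}$ we get
\begin{equation}\label{mix2}
\|E_L(xa_nx')\|_2\to0\quad\text{if } x,x'\in\cM \text{ and } a_n\in\cA \text{ is bounded and weakly null.}
\end{equation}

The next lemma is an instance of Popa's control of normalizers \cite[Theorem 3.1]{Po06a}.

\begin{lem}\label{position}
Let $A\subset\cA$ be an invariant von Neumann subalgebra on which $\Gamma$ acts freely, and put $M=A\rtimes\Gamma$. If $B\subset M$ is a Cartan subalgebra that is not unitarily conjugate to $A$, then $B\nprec_\cM\cA$ and $B\nprec_\cM L$.
\end{lem}

\begin{proof}
Since $B\nprec_MA$, there are $b_n\in\cU(B)$ with $\|b_n(g)\|_2\to0$ for all $g$. The same sequence shows that $B\nprec_\cM\cA$.

Suppose that $B\prec_\cM L$, and take $p,q,\varphi,v$ as in Theorem \ref{intertwining}. Let $u\in M$ be a unitary normalizing $B$, and put $z=v^*uv-E_L(v^*uv)$. Then $\varphi(b)z=z\varphi(pu^*bu)$ for all $b\in Bp$. If $b_n\in\cU(Bp)$ is weakly null, then \eqref{mix1} gives
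\[\|z\|_2^2=\tau\big(z^*\varphi(b_n)^*z\,\varphi(pu^*b_nu)\big)\le\|E_L(z^*\varphi(b_n)^*z)\|_2\to0.\]
Hence $v^*Mv\subset L$.

The algebra $A$ is diffuse, so it contains a Haar unitary $a$. Put $r=vv^*$. By \eqref{mix2},
\[\langle a^nra^{-n},r\rangle=\|v^*a^nv\|_2^2=\|E_L(v^*a^nv)\|_2^2\to0.\]
But by the mean ergodic theorem, the Ces\`aro limit of the left side is at least $\tau(r)^2>0$.
\end{proof}

Now let $N$ be a separable tracial von Neumann algebra, and put
\[\cL=L\ootimes N\ \subset\ \cN=\cM\ootimes N\ \subset\ \tN=(\cA(H\oplus H)\rtimes\Gamma)\ootimes N,\]
where $H$ is identified with $H\oplus0$. Write $E=E_\cN$. The rotation $R_t$ of $H\oplus H$ by the angle $t$ induces an automorphism $\alpha_t$ of $\tN$ that fixes $\cL$ pointwise.

For $x\in L^2(\cN)$, let $x_d$ be the component of $x$ whose Fourier coefficients have Hermite degree $d$. Then $E\alpha_t(x)=\sum_d\cos^d(t)x_d$, and so
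\begin{equation}\label{degree}
\|\alpha_t(x)-x\|_2^2=2\sum_{d}(1-\cos^dt)\|x_d\|_2^2\le2\|(1-E)\alpha_t(x)\|_2^2\qquad(0<t<\pi/2).
\end{equation}
The inequality is a form of Popa's transversality \cite{Po08}.

\subsection{Property (S)}
A \emph{mean at infinity} on $\Gamma$ is a state $m$ on $\ell^\infty(\Gamma)$ that vanishes on $c_0(\Gamma)$. We write $m_k(f(k))$ for $m(f)$.

\begin{lem}\label{notS}
If some mean at infinity on $\Gamma$ is invariant under conjugation by a non-amenable subgroup $\Sigma$, then $\Gamma$ does not have property (S).
\end{lem}

\begin{proof}
Otherwise $f\mapsto m_k(\int f\,d\mu(k))$ would be a mean on $\Gamma$ invariant under left translation by $\Sigma$.
\end{proof}

By \cite[Proposition 2.7]{PV14b}, $\Gamma$ has property (S) if and only if there are a tempered representation $\rho$ and a map $c:\Gamma\to H_\rho$ such that
\begin{equation}\label{array}
\lim_{k\to\infty}\|c(k)\|=\infty\quad\text{and}\quad\sup_k\|c(gkh)-\rho_gc(k)\|<\infty\ \text{ for all } g,h\in\Gamma.
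\end{equation}
This condition can be checked one mean at a time.

\begin{lem}\label{criterion}
Assume that for every mean at infinity $m$, every finite set $S\subset\Gamma$ and every $\eps>0$, there are a tempered representation $\rho$ and a bounded map $c:\Gamma\to H_\rho$ with
\[m_k\Big(\sum_{g,h\in S}\|c(gkh)-\rho_gc(k)\|^2\Big)<\eps\,m_k(\|c(k)\|^2).\]
Then $\Gamma$ has property (S).
\end{lem}

\begin{proof}
Fix $S$ and $\eps$. As $(\rho,c)$ varies, the functions
\[k\mapsto\eps\|c(k)\|^2-\sum_{g,h\in S}\|c(gkh)-\rho_gc(k)\|^2\]
form a convex cone in $\ell^\infty_\R(\Gamma)$, because we can take direct sums. This cone meets the open convex cone $\{f:\liminf_kf(k)>0\}$. Otherwise the Hahn--Banach theorem would give a mean at infinity that is non-positive on it, against the assumption. Normalizing the corresponding map, we get unit vectors $c(k)$ with $\|c(gkh)-\rho_gc(k)\|\le2\sqrt\eps$ for all $g,h\in S$ and all $k$ outside a finite set.

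Let $(S_j)_{j\ge1}$ be increasing finite symmetric sets that contain $e$ and exhaust $\Gamma$. Choose tempered representations $\rho_j$, unit vectors $c_j(k)$ and finite sets $Z_j$ with
\[\|c_j(gkh)-\rho_j(g)c_j(k)\|\le2^{-j}\qquad(g,h\in S_j,\ k\notin Z_j).\]
We may assume that $S_j\cup S_jZ_jS_j\subset Z_{j+1}$. Put $\rho=\bigoplus_j\rho_j$ and $c(k)=\bigoplus_{j:\,k\notin Z_j}c_j(k)$. Then $\|c(k)\|\to\infty$. If $g,h\in S_i$, there is at most one $j\ge i$ for which $Z_j$ contains exactly one of $k$ and $gkh$. So $\|c(gkh)-\rho_gc(k)\|^2\le4i+2$, and \eqref{array} holds.
\end{proof}

\section{The key step}

\begin{thm}\label{key}
Let $P,Q\subset\cM$ be von Neumann subalgebras with $Q$ abelian, and assume that
\[P\nprec_\cM\cA,\qquad P\nprec_\cM L,\qquad Q\nprec_\cM L.\]
Let $w_n\in\cM$ be a bounded, weakly null sequence such that $w_nQw_n^*$ commutes with $P$ for all $n$. Then $\|E_L(xw_nx')\|_2\to0$ for all $x,x'\in\cM$.
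\end{thm}

Fix a free ultrafilter $\omega$ on $\N$. Let $\cE\subset\cM^\omega$ be the linear span of the elements
\[yW(\xi)y',\qquad y,y'\in L^\omega\ominus L,\quad\xi\in H.\]
It is an $L$-bimodule. It contains $L$, since $z=u(u^*z)$ for $z\in L$ and $u=(u_{g_n})_n$ with $g_n\to\infty$.

\subsection*{Step 1: The $\cM$-bimodule generated by $\cE$}

\begin{lem}\label{formula}
For $\zeta=(\zeta_n)$ and $\zeta'=(\zeta_n')$ in $\cE$, and $a,b\in\cA$, we have
\begin{equation}\label{eqformula}
\langle a\zeta b,\zeta'\rangle=\lim_{n\to\omega}\sum_{k\in\Gamma}\tau(a\sigma_k(b))\,\langle\zeta_n(k),\zeta_n'(k)\rangle.
\end{equation}
\end{lem}

\begin{proof}
The right side does not depend on the representing sequences, and both sides are $\|\cdot\|_2$-continuous in $a$ and $b$. So we may assume that
\[a=W(\eta),\quad b=W(\eta'),\quad\zeta_n=y_nW(\xi)y_n',\quad\zeta_n'=z_nW(\xi')z_n'.\]
Here $y_n,y_n',z_n,z_n'$ are bounded sequences in $L$ that tend weakly to $0$ along $\omega$. By Kaplansky's theorem we may take them finitely supported. Then
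\[\langle a\zeta_nb,\zeta_n'\rangle=\sum_k\ \sum_{gh=g'h'=k}y_n(g)y_n'(h)\overline{z_n(g')z_n'(h')}\ \tau\big(W(\eta+\pi_k\eta'+\pi_g\xi-\pi_{g'}\xi')\big).\]
The last trace equals
\[\tau(a\sigma_k(b))\ \tau\big(W(\pi_g\xi-\pi_{g'}\xi')\big)\ \phi_1(g)\phi_2(h)\phi_3(g')\phi_4(h'),\]
where
\[\phi_1(g)=e^{-\langle\eta,\pi_g\xi\rangle},\quad\phi_2(h)=e^{-\langle\pi_h\eta',\xi\rangle},\quad\phi_3(g')=e^{\langle\eta,\pi_{g'}\xi'\rangle},\quad\phi_4(h')=e^{\langle\pi_{h'}\eta',\xi'\rangle}.\]
These real functions belong to the Fourier--Stieltjes algebra of $\Gamma$. So the multipliers $T_i:u_g\mapsto\phi_i(g)u_g$ are bounded on $L$ for the operator norm. We have shown that
\[\langle a\zeta_nb,\zeta_n'\rangle=\sum_k\tau(a\sigma_k(b))\langle\hat\zeta_n(k),\hat\zeta_n'(k)\rangle,\]
with $\hat\zeta_n=T_1(y_n)W(\xi)T_2(y_n')$ and $\hat\zeta_n'=T_3(z_n)W(\xi')T_4(z_n')$.

Since $\pi$ is mixing, $\phi_i-1\in c_0(\Gamma)$. Hence $\|T_1(y_n)-y_n\|_2\to0$ along $\omega$, and likewise for the other three sequences. So $(\hat\zeta_n)$ and $(\hat\zeta_n')$ also represent $\zeta$ and $\zeta'$.
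\end{proof}

\begin{prop}\label{nocentral}
Let $y,y'\in L^\omega\ominus L$ and $z\in\cM$.
\begin{enumerate}[(1)]
\item We have $E_\cM(yzy')=E_L(yE_L(z)y')$.
\item If $P\subset\cM$ satisfies $P\nprec_\cM\cA$ and $P\nprec_\cM L$, then $x\big(yzy'-E_\cM(yzy')\big)x'$ is orthogonal to $P'\cap\cM^\omega$ for all $x,x'\in\cM$.
\end{enumerate}
\end{prop}

\begin{proof}
By linearity and continuity we may take $z=W(\xi)u_g$, so that $yzy'\in\cE$.

(1) Formula \eqref{eqformula} with $b=1$ and $\zeta'=u_h$ gives $\langle a\zeta,u_h\rangle=\tau(a)\langle\zeta,u_h\rangle$. Thus $E_\cM(\zeta)=E_L(\zeta)$ for all $\zeta\in\cE$. Now use $E_{L^\omega}(yzy')=yE_L(z)y'$.

(2) Let $\cE_0=\{\zeta\in\cE:E_L(\zeta)=0\}$. By the above, $yzy'-E_\cM(yzy')\in\cE_0$. Let $\mathcal W\subset L^2(\cM^\omega)$ be the closed span of $\cA\cE_0\cA$, which is an $\cM$-bimodule. The projection onto $\mathcal W$ is $\cM$-bimodular. So it suffices to show that $\mathcal W$ has no non-zero $P$-central vector.

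Let $K_0\subset L^2(\cA^\omega)$ be the closed span of the vectors
\[f=\Big(\sum_gc_n(g)\sigma_g(a)\Big)_n,\qquad a\in\cA\ominus\C,\quad\sup_n\|c_n\|_{\ell^1(\Gamma)}\le1.\]
It is invariant under the action of $\Gamma$ on $\cA^\omega$.

\emph{Claim. The representation of $\Gamma$ on $K_0$ is mixing.}

Let $f,f'$ be two such vectors, with data $(c_n,a)$ and $(c_n',a')$. Given $\eps>0$, choose a finite set $S$ with $|\langle\sigma_g(a),a'\rangle|\le\eps$ for $g\notin S$. Then $|\langle\sigma_h(f),f'\rangle|\le\eps+\|a\|_2\|a'\|_2\,\psi(h)$, where
\[\psi(h)=\lim_{n\to\omega}\sum_{g,g':\ g'^{-1}hg\in S}|c_n(g)||c_n'(g')|.\]
Since $\sum_h\psi(h)\le|S|$, the claim follows.

For $\zeta\in\cE_0$, put $\zeta(k)=(\zeta_n(k))_n\in\cA^\omega$. The $k$-th Fourier coefficient of $y_nW(\xi)y_n'$ is $\sum_gy_n(g)y_n'(g^{-1}k)\sigma_g(W(\xi))$, and the scalars in this sum are bounded in $\ell^1$. Since $\tau(\zeta(k))=0$, we get $\zeta(k)\in K_0$. Put $\zeta_\infty=\zeta-\sum_k\zeta(k)u_k$; this is the component of $\zeta$ orthogonal to $\cA^\omega\rtimes\Gamma$. As $\tau(a\sigma_k(b))\to\tau(a)\tau(b)$ when $k\to\infty$, formula \eqref{eqformula} reads, for $\zeta,\zeta'\in\cE_0$,
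\begin{equation}\label{split}
\langle a\zeta b,\zeta'\rangle=\sum_k\tau(a\sigma_k(b))\langle\zeta(k),\zeta'(k)\rangle+\tau(a)\tau(b)\langle\zeta_\infty,\zeta'_\infty\rangle.
\end{equation}
Consider the $\cM$-bimodules
\[\mathcal V_1=L^2(\cM)\otimes K_0,\qquad\mathcal V_2=L^2(\cM)\otimes_LL^2(\cM^\omega)\otimes_LL^2(\cM),\]
where the first has the structure $au_g\cdot(x\otimes f)\cdot x'=au_gxx'\otimes\sigma_g(f)$. The map
\[\cE_0\ni\zeta\longmapsto\Big(\sum_ku_k\otimes\zeta(k)\Big)\oplus(1\otimes\zeta_\infty\otimes1)\in\mathcal V_1\oplus\mathcal V_2\]
commutes with left and right multiplication by the $u_g$. By \eqref{split}, it extends to an $\cM$-bimodular isometry of $\mathcal W$ into $\mathcal V_1\oplus\mathcal V_2$.

Since $P\nprec_\cM\cA$, there are $v_i\in\cU(P)$ with $\|v_i(g)\|_2\to0$ for every $g$. For $x,x'\in\cM$ and $f,f'\in K_0$, the claim gives
\[|\langle v_i(x\otimes f)v_i^*,x'\otimes f'\rangle|\le\|x\|\|x'\|\Big(\sum_g|\langle\sigma_g(f),f'\rangle|^2\|v_i(g)\|_2^2\Big)^{1/2}\to0.\]
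So $\mathcal V_1$ has no non-zero $P$-central vector.

Since $P\nprec_\cM L$, there are $v_i\in\cU(P)$ with $\|E_L(x'^*v_ix)\|_2\to0$ for all $x,x'\in\cM$. For $\eta,\eta'\in L^2(\cM^\omega)\otimes_LL^2(\cM)$ we then have
\[|\langle v_i(x\otimes\eta)v_i^*,x'\otimes\eta'\rangle|\le\|E_L(x'^*v_ix)\eta\|\,\|\eta'\|\to0.\]
So $\mathcal V_2$ has none either.
\end{proof}

\begin{cor}\label{ug}
If $B\subset\cM$ is abelian, $B\nprec_\cM\cA$ and $B\nprec_\cM L$, then $\|E_B(xu_gx')\|_2\to0$ as $g\to\infty$, for all $x,x'\in\cM$.
\end{cor}

\begin{proof}
Let $g_n\to\infty$, and choose $h_n\to\infty$ with $h_n^{-1}g_n\to\infty$. Apply Proposition \ref{nocentral}(2) to $y=(u_{h_n})$, $z=1$ and $y'=(u_{h_n^{-1}g_n})$. It shows that $(xu_{g_n}x')_n$ is orthogonal to $B^\omega\subset B'\cap\cM^\omega$, for every $\omega$.
\end{proof}

\subsection*{Step 2: Proof of Theorem \ref{key}}
We may assume that $w_n,x,x'$ are contractions. Put
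\[w=(w_n)_n,\qquad y=(E_L(xw_nx'))_n\in L^\omega\ominus L,\qquad\xi=x^*yx'^*.\]
Then $\tau(w^*\xi)=\|y\|_2^2$. As $\omega$ is arbitrary, it suffices to prove that $y=0$.

Let $(p_i)$ be a finite partition of unity by projections of $Q$, and put $q_i=wp_iw^*$. These are positive elements of $P'\cap\cM^\omega$, and
\[\sum_i\|q_i\|_2^2=\Big\|\sum_ip_iw^*wp_i\Big\|_2^2\le1.\]
On the one hand,
\[\sum_i\tau(q_i\,\xi p_i\xi^*)=\Big\|\sum_ip_iw^*\xi p_i\Big\|_2^2\ge|\tau(w^*\xi)|^2=\|y\|_2^4.\]
On the other hand, $\xi p_i\xi^*=x^*yz_iy^*x$ with $z_i=x'^*p_ix'\in\cM$. The two parts of Proposition \ref{nocentral} give
\[\tau(q_i\,\xi p_i\xi^*)=\tau\big(q_i\,x^*E_\cM(yz_iy^*)x\big)\le\|q_i\|_2\,\|E_L(z_i)\|_2.\]
By the Cauchy--Schwarz inequality,
\[\|y\|_2^8\le\sum_i\|E_L(x'^*p_ix')\|_2^2=\Big\|\sum_ip_i\,x'e_Lx'^*\,p_i\Big\|_{2,\Tr}^2.\]
As the partition is refined, the projections $T\mapsto\sum_ip_iTp_i$ of $L^2(\langle\cM,e_L\rangle,\Tr)$ decrease to the projection onto the $Q$-central vectors. That projection is zero because $Q\nprec_\cM L$. Hence $y=0$.\qed

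\section{Deformation/rigidity for escaping homomorphisms}

We use the notation $\cL\subset\cN\subset\tN$, $E$ and $\alpha_t$ of Section \ref{gauss}.

\begin{defn}
Let $p\in\cN$ be a non-zero projection. A homomorphism $\theta:\Gamma\to\cU(p\cN p)$ \emph{escapes} if $\|E_\cL(x\theta_kx')\|_2\to0$ as $k\to\infty$, for all $x,x'\in\cN$.
\end{defn}

Put $K=L^2(\cA)\ominus\C$. For $j\ge0$ let
\[\cN_j=\big((\cA\ootimes\cA^{\otimes2^j})\rtimes\Gamma\big)\ootimes N\supset\cN,\]
where $\Gamma$ acts diagonally. Let $\cH_j\subset L^2(\cN_j)$ be the $\cN$-bimodule of vectors whose Fourier coefficients lie in $L^2(\cA)\otimes K^{\otimes2^j}\otimes L^2(N)$. Thus $\cN_0=\tN$ and $\cH_0=L^2(\tN)\ominus L^2(\cN)$.

\begin{thm}\label{escape}
Assume that $\theta:\Gamma\to\cU(p\cN p)$ escapes.
\begin{enumerate}[(1)]
\item No infinite subgroup of $\Gamma$ has the relative property (T).
\item If the representation $\Ad\theta$ on $p\cH_jp$ is tempered for some $j$, then $\Gamma$ has property (S).
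\end{enumerate}
\end{thm}

\subsection{An orthogonality lemma}
Let $m$ be a mean at infinity. Let $\cK$ be the Hilbert space obtained by separation and completion from the bounded families $(\xi_k)_{k\in\Gamma}$ in $L^2(\tN)$, with
\[\langle\xi,\eta\rangle_m=m_k(\langle\xi_k,\eta_k\rangle).\]
Every bounded operator on $L^2(\tN)$ acts on $\cK$ term by term, and this action is a $*$-representation. Let $\cK_0\subset\cK$ be the closure of the families in $\tN$ that are bounded in operator norm. For $t\in\R$, let $X_t\subset\cK_0$ be the closed span of the families
\[(a\,\alpha_t(x_k)\,b)_k,\qquad a,b\in\tN,\quad x_k\in\cN,\quad\sup_k\|x_k\|<\infty.\]
We regard $\theta=(\theta_k)_k$ as a vector of $X_0$. We call it \emph{$m$-rigid} if $\|\alpha_t(\theta)-\theta\|_m\to0$ as $t\to0$.

\begin{lem}\label{orth}
If $\theta$ escapes and is $m$-rigid, then $\theta\perp X_0\cap X_t$ for all $0<t<\pi/2$.
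\end{lem}

\begin{proof}
For a finite dimensional subspace $F\subset H$ and $g\in\Gamma$, put $F_g=F+\pi_gF$. Define projections $\sQ^F\le\sP_s^F$ on $L^2(\tN)$ as follows. On the $g$-th Fourier coefficient, they act as the conditional expectations onto
\[\cA(F_g\oplus F_g)\ootimes N\qquad\text{and}\qquad\cA\big((F_g\oplus F_g)+R_s(H\oplus0)\big)\ootimes N,\]
respectively. The product of the projections onto $F_g^\perp\oplus0$ and $R_t(F_g^\perp\oplus0)$ has norm at most $\cos t$. By second quantization, $\|\sP_0^F\sP_t^F-\sQ^F\|\le\cos t$.

These projections increase with $F$. So on $\cK$ they converge strongly to projections $\sQ\le\sP_s$, and
\[\|\sP_0\sP_t-\sQ\|\le\cos t<1.\]
It follows that a vector fixed by both $\sP_0$ and $\sP_t$ is fixed by $\sQ$.

Let $a=W(\eta)u_g\otimes n$ and $b=u_hW(\eta')\otimes n'$, with $\eta,\eta'\in F\oplus F$. Then $\sP_s^F$ fixes $a\alpha_s(x)b$ for all $x\in\cN$. By density, $\sP_s$ fixes $X_s$ pointwise. So $\sQ$ fixes $X_0\cap X_t$ pointwise, and it remains to show that $\sQ^F\theta=0$ in $\cK$ for every $F$.

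Let $D_d$ be the projection of $L^2(\cN)$ onto Hermite degree at most $d$. By \eqref{degree}, for all $0<s<\pi/2$,
\[\limsup_{d\to\infty}\|(1-D_d)\theta\|_m\le\|\alpha_s(\theta)-\theta\|_m.\]
So $m$-rigidity reduces the problem to showing that $\sQ^FD_d\theta=0$ for every $d$.

Let $(f_i)$ be an orthonormal basis of the finite dimensional space of polynomials of degree at most $d$ in $L^2(\cA(F))$. The polynomials of degree at most $d$ in $L^2(\cA(F_g))$ lie in the span of the products $f_i\sigma_g(f_{i'})$. By mixing, the Gram matrix of these products tends to the identity as $g\to\infty$. So its non-zero eigenvalues are bounded below, uniformly in $g\in\Gamma$. This gives a constant $C$ such that, for all $x\in\cN$,
\[\|\sQ^FD_dx\|_2^2\le C\sum_{i,i'}\sum_g\big\|(\tau\otimes\mathrm{id})\big(f_i^*\,x(g)\,\sigma_g(f_{i'}^*)\big)\big\|_2^2=C\sum_{i,i'}\|E_\cL(f_i^*xf_{i'}^*)\|_2^2.\]
We have $\|f\theta_kf'\|_2\le\|f\|_4\|f'\|_4$, and the $f_i$ are $L^4$-limits of bounded functions. Since $\theta$ escapes, the right side therefore tends to $0$ for $x=\theta_k$ as $k\to\infty$.
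\end{proof}

\subsection{Proof of Theorem \ref{escape}(1)}
Suppose that an infinite subgroup $\Gamma_0<\Gamma$ has the relative property (T). Let $\Gamma$ act on $\alpha_t(p)L^2(\tN)p$ by $g\cdot\xi=\alpha_t(\theta_g)\xi\theta_g^*$. As $t\to0$, the vectors $\alpha_t(p)p$ are almost invariant and tend to $p$. The relative property (T) provides $\Gamma_0$-invariant vectors close to almost invariant ones \cite{Jo05}. So there are $\xi_t\in L^2(\tN)$ with
\[\alpha_t(\theta_k)\xi_t=\xi_t\theta_k\quad(k\in\Gamma_0),\qquad\lim_{t\to0}\|\xi_t-p\|_2=0.\]
In particular, for $k\in\Gamma_0$,
\[\|\alpha_t(\theta_k)-\theta_k\|_2\le\|\alpha_t(p)-\xi_t\|_2+\|\xi_t-p\|_2.\]
Let $m$ be a mean at infinity concentrated on $\Gamma_0$. Then $\theta$ is $m$-rigid, and $\xi_t\theta=\alpha_t(\theta)\xi_t$ belongs to $X_0\cap X_t$. But $\langle\xi_t\theta,\theta\rangle_m=\tau(\xi_tp)$ is non-zero for small $t$. This contradicts Lemma \ref{orth}.\qed

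\subsection{Proof of Theorem \ref{escape}(2)}
We check the hypothesis of Lemma \ref{criterion}. Fix a mean at infinity $m$ and a finite set $S\subset\Gamma$.

\emph{Claim. There are $R,\kappa>0$ such that for every $\delta>0$ one can find $z_k\in p\tN p$, $k\in\Gamma$, with}
\begin{equation}\label{zk}
\begin{gathered}
E(z_k)=0,\qquad\|z_k\|\le2R,\qquad\|z\|_m\ge\kappa,\\
m_k\big(\|z_{gkh}-\theta_gz_k\theta_h\|_2^2\big)\le\delta^2\quad\text{for all } g,h\in S.
\end{gathered}
\end{equation}

\textbf{Case 1: $\theta$ is not $m$-rigid.}
By \eqref{degree}, there is $\kappa>0$ such that $\|(1-E)\alpha_t(\theta)\|_m\ge2\kappa$ for arbitrarily small $t>0$. For such $t$, put $z_k=p\,(1-E)(\alpha_t(\theta_k))\,p$. Then
\begin{align*}
\|z_k-(1-E)\alpha_t(\theta_k)\|_2&\le2\|\alpha_t(p)-p\|_2,\\
\|z_{gkh}-\theta_gz_k\theta_h\|_2&\le\|\alpha_t(\theta_g)-\theta_g\|_2+\|\alpha_t(\theta_h)-\theta_h\|_2.
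\end{align*}
So \eqref{zk} holds with $R=1$ when $t$ is small enough.

\textbf{Case 2: $\theta$ is $m$-rigid.}
Fix $0<t<\pi/2$ with $\langle\alpha_t(\theta),\theta\rangle_m\ne0$. Let $\Phi$ be the projection of $\cK_0$ onto $X_t$; it is $\tN$-bimodular. The vector $\zeta=\Phi(\theta)$ is non-zero, and $\zeta=p\zeta p$.

If we had $E(\zeta)=\zeta$, then $\zeta$ would lie in $X_0\cap X_t$. Lemma \ref{orth} would then give $\|\zeta\|_m^2=\langle\zeta,\theta\rangle_m=0$. So
\[\kappa=\tfrac14\|(1-E)\zeta\|_m>0.\]
Choose $R$ and a family $\zeta'$ in $p\tN p$, bounded by $R$ in operator norm, with $\|\zeta-\zeta'\|_m\le\kappa$.

Let $\Pi$ be the nearest point projection of $L^2(\tN)$ onto the closed convex set $\{x\in p\tN p:\|x\|\le R\}$. This map is $1$-Lipschitz. It satisfies $\Pi(\xi)=\Pi(p\xi p)$ and $\Pi(\theta_g\xi\theta_h)=\theta_g\Pi(\xi)\theta_h$.

For $u,v\in\cU(\tN)$, consider the projection $\xi\mapsto uE_{\alpha_t(\cN)}(u^*\xi v^*)v$ of $L^2(\tN)$. Acting term by term, these projections preserve $\cK_0$, and their supremum on $\cK_0$ is $\Phi$. So $\Phi$ is a strong limit of elements of the $*$-algebra they generate. Hence there is a single bounded operator $T$ on $L^2(\tN)$ such that
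\[\|T\theta-\zeta\|_m\le\min(\kappa,\delta/2),\qquad\|T(\theta_g\theta\theta_h)-\theta_g\zeta\theta_h\|_m\le\delta/2\quad(g,h\in S).\]
Put $z_k=(1-E)\Pi(T\theta_k)$. We have
\[\|\Pi(T\theta)-\zeta\|_m\le\|T\theta-\zeta'\|_m+\kappa\le3\kappa,\]
and so $\|z\|_m\ge\kappa$. Moreover,
\[\|z_{gkh}-\theta_gz_k\theta_h\|_2\le\|T(\theta_g\theta_k\theta_h)-\theta_gT(\theta_k)\theta_h\|_2.\]
This gives \eqref{zk} and proves the claim.

\medskip
Now put $c_0(k)=z_k\theta_k^*\in p\cH_0p$. Then $\|c_0(k)\|_2=\|z_k\|_2$ and
\[\|c_0(gkh)-\theta_gc_0(k)\theta_g^*\|_2=\|z_{gkh}-\theta_gz_k\theta_h\|_2.\]
Let $\iota_1,\iota_2:\cN_i\to\cN_{i+1}$ be the embeddings that are the identity on $\cN$ and place $\cA^{\otimes2^i}$ in the first, respectively the second, half of $\cA^{\otimes2^{i+1}}$. They satisfy $\tau(\iota_1(x)\iota_2(x'))=\tau(E_\cN(x)E_\cN(x'))$. Define inductively
\[c_{i+1}(k)=\iota_1(c_i(k))\,\iota_2(c_i(k))^*\in p\cH_{i+1}p.\]
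Then $\|c_i(k)\|\le(2R)^{2^i}$, and
\begin{gather*}
\|c_{i+1}(k)\|_2^2=\tau\big(E_\cN(c_i(k)^*c_i(k))^2\big)\ge\|c_i(k)\|_2^4,\\
\|c_{i+1}(gkh)-\theta_gc_{i+1}(k)\theta_g^*\|_2\le2(2R)^{2^i}\|c_i(gkh)-\theta_gc_i(k)\theta_g^*\|_2.
\end{gather*}
Thus $m_k(\|c_j(k)\|_2^2)\ge\kappa^{2^{j+1}}$, whereas
\[m_k\big(\|c_j(gkh)-\theta_gc_j(k)\theta_g^*\|_2^2\big)\le C\delta^2\qquad(g,h\in S),\]
with $C$ depending only on $R$ and $j$. Since $\delta$ is arbitrary, Lemma \ref{criterion} applies.\qed

\section{Proofs of the main theorems}

\begin{prop}\label{transfer}
Let $A\subset\cA$ be an invariant von Neumann subalgebra on which $\Gamma$ acts freely. Suppose that $M=A\rtimes\Gamma$ does not have a unique group measure space Cartan subalgebra. Then, for suitable $N$ and $p$, there is an escaping homomorphism $\theta:\Gamma\to\cU(p\cN p)$. If $\pi^{\otimes l}$ is tempered and $2^j\ge l$, then $\Ad\theta$ is tempered on $p\cH_jp$.
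\end{prop}

\begin{proof}
Write $M=qM_1q$, where $M_1=B_1\rtimes\Lambda$, $q\in B_1$, and $B=B_1q$ is not conjugate to $A$. Let $v_s$, $s\in\Lambda$, be the canonical unitaries of $M_1$. By Lemma \ref{position}, $B\nprec_\cM\cA$ and $B\nprec_\cM L$.

\emph{Construction of $\theta$.}
By ergodicity, there are partial isometries $e_1,\dots,e_r\in M_1$ with
\[e_iB_1e_i^*\subset B_1,\qquad e_i^*B_1e_i\subset B_1,\qquad e_i^*e_i\le q,\qquad\sum_ie_ie_i^*=1.\]
They define a normal embedding
\[\psi:M_1\to M\otimes\mathbb M_r(\C),\qquad\psi(x)=(e_i^*xe_{i'})_{i,i'}.\]
Each entry $w$ of $\psi(v_s)$ satisfies $wBw^*\subset B$, and the entries tend weakly to $0$ as $s\to\infty$. Theorem \ref{key} with $P=Q=B$ gives
\begin{equation}\label{vs}
\lim_{s\to\infty}\big\|E_{L\otimes\mathbb M_r(\C)}(x\psi(v_s)x')\big\|_2=0\qquad(x,x'\in\cM\otimes\mathbb M_r(\C)).
\end{equation}

Let $\Delta:M_1\to L\Lambda\ootimes M_1$ be the dual coaction, $\Delta(bv_s)=v_s\otimes bv_s$. Since $\Delta(q)=1\otimes q$, it maps $M$ into $L\Lambda\ootimes M$. Put
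\[N=\mathbb M_r(\C)\otimes M,\qquad p=\psi(1)\otimes1,\qquad\theta_g=(\psi\otimes\mathrm{id})\Delta(u_g).\]

\emph{The homomorphism $\theta$ escapes.}
Write $u_g=\sum_sb_{g,s}v_s$, where $b_{g,s}=E_B(u_g\,qv_s^*q)$. For $x,x'\in\cM\otimes\mathbb M_r(\C)$ we have
\[\big\|E_\cL\big((x\otimes1)\theta_g(x'\otimes1)\big)\big\|_2^2=\sum_s\|b_{g,s}\|_2^2\,\big\|E_{L\otimes\mathbb M_r(\C)}(x\psi(v_s)x')\big\|_2^2.\]
Here $\sum_s\|b_{g,s}\|_2^2=1$. By Corollary \ref{ug}, $\|b_{g,s}\|_2\to0$ as $g\to\infty$, for each fixed $s$. Together with \eqref{vs}, this shows that the sum tends to $0$. Since $E_\cL$ is $(1\otimes M)$-bimodular, linearity and density show that $\theta$ escapes.

\emph{Temperedness.}
The representation $K^{\otimes2^j}$ is contained in a direct sum of complexified tensor powers $\pi^{\otimes d}$ with $d\ge l$, so it is tempered. As an $\cN$-bimodule, $\cH_j$ is $L^2(\cN)\otimes K^{\otimes2^j}$, with $u_g$ acting diagonally on the left. Hence $\cH_j$ is weakly contained in
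\[L^2(\cN)\otimes\ell^2(\Gamma)\cong L^2(\cN)\otimes_{\cA\ootimes N}L^2(\cN).\]
Since $\cA$ is amenable, this is in turn weakly contained in $L^2(\cM)\otimes L^2(\cM)\otimes L^2(N)$.

Cut the latter bimodule by $p$ on both sides, and restrict it to $L\Lambda\ootimes M$ through $\psi\otimes\mathrm{id}$. The result is contained in a multiple of $(\ell^2(\Lambda)\otimes\ell^2(\Lambda))\otimes L^2(M)$, where the first factor is the coarse $L\Lambda$-bimodule.

Now view $(\ell^2(\Lambda)\otimes\ell^2(\Lambda))\otimes L^2(M_1)$ as an $M_1$-bimodule through $\Delta$. It is the direct sum of the copies of $L^2(M_1)\otimes_{B_1}L^2(M_1)$ generated by the vectors $\delta_s\otimes\delta_e\otimes1$, $s\in\Lambda$. Since $B_1$ is amenable, it is weakly contained in the coarse $M_1$-bimodule.

Cutting by $q$, we conclude that $\Ad\theta$ on $p\cH_jp$ is weakly contained in the representation $g\mapsto\Ad u_g$ on the coarse $M$-bimodule. That representation is a multiple of the regular one.
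\end{proof}

\begin{proof}[Proof of Theorem A]
Combine Proposition \ref{transfer} and Theorem \ref{escape}(1).
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that uniqueness fails. By Proposition \ref{transfer} and Theorem \ref{escape}(2), $\Gamma$ has property (S). So by assumption $\Gamma$ is weakly amenable. Weakly amenable groups are exact \cite[Chapter 12]{BO08}, hence $\Gamma$ is biexact. By \cite[Theorem 1.1]{PV14b}, every free ergodic pmp action of a non-amenable, weakly amenable, biexact group gives a factor with a unique Cartan subalgebra. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C]
In each case we check that the group measure space Cartan subalgebra is unique and that the action is OE-superrigid. By \cite{Si55}, these two facts give W$^*$-superrigidity.

(1) Uniqueness is Theorem A. Gaussian actions are $s$-malleable \cite{Fu07}. By \cite[Theorem 0.3]{Po07}, the free quotients of a free mixing $s$-malleable action of an ICC group with an infinite wq-normal subgroup with the relative property (T) are OE-superrigid.

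(2) Uniqueness follows from Lemma \ref{notS} and Theorem B. Tucker-Drob \cite{TD20} proved that the Bernoulli shift $\Gamma\curvearrowright[0,1]^\Gamma$ of a non-amenable inner amenable group is $\mathcal U_{\mathrm{fin}}$-cocycle superrigid. By \cite[Section 5]{Po07}, the free quotients of a weakly mixing $\mathcal U_{\mathrm{fin}}$-cocycle superrigid action of an ICC group are OE-superrigid.

(3) Non-amenable biexact groups are properly proximal \cite{BIP21}. So $\Gamma$ is not biexact and, being exact, it does not have property (S). Theorem B gives uniqueness. The OE-superrigidity of the Bernoulli shift of a non-amenable, ICC, exact, non properly proximal group is \cite[Theorem 1.4]{Di22}.
\end{proof}

\begin{thebibliography}{PV14b}

\bibitem[Bo12]{Bo12} R. Boutonnet, \emph{On solid ergodicity for Gaussian actions}, J. Funct. Anal. 263 (2012).

\bibitem[Bo13]{Bo13} R. Boutonnet, \emph{W$^*$-superrigidity of mixing Gaussian actions of rigid groups}, Adv. Math. 244 (2013); arXiv:1209.6227.

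\bibitem[Bo14]{Bo14} R. Boutonnet, \emph{Plusieurs aspects de rigidit\'e des alg\`ebres de von Neumann}, PhD thesis, ENS Lyon, 2014.

\bibitem[BIP21]{BIP21} R. Boutonnet, A. Ioana, J. Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem[BO08]{BO08} N. Brown, N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, AMS, 2008.

\bibitem[CS13]{CS13} I. Chifan, T. Sinclair, \emph{On the structural theory of II$_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem[CSV12]{CSV12} Y. Cornulier, Y. Stalder, A. Valette, \emph{Proper actions of wreath products and generalizations}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem[Di22]{Di22} C. Ding, \emph{First $\ell^2$-Betti numbers and proper proximality}, arXiv:2211.05951.

\bibitem[Di24]{Di24} C. Ding, \emph{A unique Cartan subalgebra result for Bernoulli actions of weakly amenable groups}, arXiv:2404.08182.

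\bibitem[Dr17]{Dr17} D. Drimbe, \emph{W$^*$-superrigidity for coinduced actions}, arXiv:1711.04943.

\bibitem[Fu07]{Fu07} A. Furman, \emph{On Popa's cocycle superrigidity theorem}, Int. Math. Res. Not. (2007).

\bibitem[Io11]{Io11} A. Ioana, \emph{W$^*$-superrigidity for Bernoulli actions of property (T) groups}, J. Amer. Math. Soc. 24 (2011).

\bibitem[Io15]{Io15} A. Ioana, \emph{Cartan subalgebras of amalgamated free product II$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[Io18]{Io18} A. Ioana, \emph{Rigidity for von Neumann algebras}, Proceedings of the ICM 2018; arXiv:1712.00151.

\bibitem[IPV13]{IPV13} A. Ioana, S. Popa, S. Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. 178 (2013).

\bibitem[Jo05]{Jo05} P. Jolissaint, \emph{On property (T) for pairs of topological groups}, Enseign. Math. 51 (2005).

\bibitem[Oz12]{Oz12} N. Ozawa, \emph{Examples of groups which are not weakly amenable}, Kyoto J. Math. 52 (2012).

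\bibitem[PS12]{PS12} J. Peterson, T. Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem[Po06a]{Po06a} S. Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. 165 (2006).

\bibitem[Po06b]{Po06b} S. Popa, \emph{On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. 163 (2006).

\bibitem[Po07]{Po07} S. Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of w-rigid groups}, Invent. Math. 170 (2007).

\bibitem[Po08]{Po08} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. 21 (2008).

\bibitem[PV10]{PV10} S. Popa, S. Vaes, \emph{Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity}, Invent. Math. 182 (2010).

\bibitem[PV14a]{PV14a} S. Popa, S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups}, Acta Math. 212 (2014).

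\bibitem[PV14b]{PV14b} S. Popa, S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014).

\bibitem[Si55]{Si55} I. M. Singer, \emph{Automorphisms of finite factors}, Amer. J. Math. 77 (1955).

\bibitem[TD20]{TD20} R. Tucker-Drob, \emph{Invariant means and the structure of inner amenable groups}, Duke Math. J. 169 (2020).

\end{thebibliography}

\end{document}
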